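\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bmm}{{\mathbf m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\tP}{\widetilde{\Pi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
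\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\title[Deligne's conjecture for spinor $L$-functions]{Modular symbols on the Siegel threefold and Deligne's conjecture for spinor $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a cuspidal Siegel eigenform of degree two, level one and scalar weight which is not a Saito--Kurokawa lift. We prove Deligne's conjecture for the rank-four motive attached to $F$ in the cohomology of the Siegel threefold. The result is exact: it gives rationality over the Hecke field together with the reciprocity law, and it needs no non-vanishing hypothesis. In even weight it holds for every Dirichlet twist.
\end{abstract}

\maketitle

The critical values of the Dirichlet twists of an elliptic newform are governed by two numbers, one for each parity of the twist. This theorem of Manin and Shimura \cite{shimura} has two aspects. The first is that two such numbers exist. The second is that they are integrals of an algebraic differential form over rational cycles, so that they are the periods $c^\pm$ of a motive. It is the second aspect that makes the theorem a case of Deligne's conjecture \cite{deligne}.

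In higher rank much is known about the first aspect. Grobner and Raghuram \cite{grobner-raghuram} established it for cohomological representations of $\GL_{2n}$ of symplectic type. Harder and Raghuram \cite{harder-raghuram} expressed ratios of successive critical values through a relative period which is expected to be $c^+/c^-$. For orthogonal type this quotient should be trivial, and Bhagwat and Raghuram \cite{bhagwat-raghuram} proved the resulting rationality statement; see \cite{ccdr} for later developments. For symplectic type no such simplification is expected. There $c^+$ and $c^-$ are determinants of size $n$, and already for $n=2$ an $L$-value has to be identified with an expression which is quadratic in the periods. In this article we do so for the spinor $L$-functions of Siegel modular forms of degree two.

\medskip

Let $F\in S_k(\Sp_4(\Z))$ be a Hecke eigenform outside the Maass space, and $E$ its Hecke field, which is totally real. The form $F$ cuts out a piece $M$ of rank $4$ over $E$ in the third cohomology of the moduli space of principally polarised abelian surfaces. Its Hodge types are $(2k-3,0)$, $(k-1,k-2)$ and their conjugates. For $\iota:E\to\C$, its $L$-function is Andrianov's spinor $L$-function $L(s,{}^\iota F)$, and the only critical point is $s=k-1$. Let $c^\pm({}^\iota F)$ be the $\iota$-components of Deligne's periods of $M(k-1)$; see Sect.\,\ref{sec:motive}. For a primitive Dirichlet character $\xi$, let $\g(\xi)$ be its Gauss sum. All $L$-functions are written without $\Gamma$-factors.

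\begin{theorem}\label{thm:main}
With notations as above, we have:
\begin{enumerate}
\item[(i)] There is an element $x\in E$ such that $L(k-1,{}^\iota F)=\iota(x)\,c^+({}^\iota F)$ for every $\iota$. In other words, Deligne's conjecture holds for $M(k-1)$.

\smallskip
\item[(ii)] Suppose $k$ is even. If $\xi(-1)=\pm1$, then
$$
\frac{L(k-1,{}^\iota F,\xi)}{\g(\xi)^2\,c^\pm({}^\iota F)}\ \in\ \iota(E)\,\Q(\xi).
$$

\item[(iii)] In the situation of (ii), for every $\eta\in{\rm Gal}(\bar\Q/\Q)$,
$$
\eta\left(\frac{L(k-1,{}^\iota F,\xi)}{\g(\xi)^2\,c^\pm({}^\iota F)}\right)
=\frac{L(k-1,{}^{\eta\circ\iota} F,{}^\eta\xi)}{\g({}^\eta\xi)^2\,c^\pm({}^{\eta\circ\iota} F)}.
$$
\end{enumerate}
\end{theorem}

If $k$ is odd, the functional equation \cite{andrianov} forces $L(k-1,{}^\iota F)=0$, and (i) is trivial. \emph{Hence we assume from now on that $k$ is even.} The existence of $F$ then implies $k\geq20$.

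The closest earlier results concern automorphic periods. Harris \cite{harris-occult} expressed critical spinor values through his occult periods. Loeffler, Pilloni, Skinner and Zerbes \cite{lpsz} showed that the product of two values of opposite parity is a Whittaker period in coherent cohomology. Both works use the de Rham structure of $M$ and not its Betti structure. The motivic periods were studied by Yoshida \cite{yoshida}, and Deligne's conjecture for them is a hypothesis in the work of Horawa and Prasanna \cite{horawa-prasanna}. Chen's theorems \cite{chen} give Deligne's conjecture for many motives built from those of elliptic modular forms; for these, $c^\pm$ is a monomial in the classical periods.

\medskip

The space $F^{k-1}M_\dR\otimes\C$ is spanned by a holomorphic class $\omega_F$ and a generic class $\omega_W$. We integrate both over modular symbols attached to the Levi subgroup $\GL_2$. The resulting periods are values of Dirichlet series of Koecher--Maass type, which have no Euler product, and we do not evaluate them. Instead we weight the cycles by the genus character of a discriminant $D$. The cycles lie in the plus part of homology if $D>0$, and in the minus part if $D<0$. The main step (Thm.\,\ref{thm:exchange}) is that changing the sign of $D$ \emph{exchanges the two Dirichlet series}, up to constants. The reason is that the holomorphic form for one sign and the generic form for the other have the same theta lift to $\Mp_4$. This mechanism goes back to Waldspurger \cite{waldspurger}, and the twisted theta kernel is modelled on that of Kohnen \cite{kohnen}.

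Combined with Poincar\'e duality, the exchange gives a rational bilinear form on the plus part of homology. That space has dimension two, so the skew part of the form computes the determinant $c^+$, provided that it is non-zero. This is a question of one sign, which is decided by the square of a Gauss sum and the Hodge--Riemann relations (Prop.\,\ref{prop:alternating}). The formulas of Furusawa--Morimoto \cite{fm} and Chen--Ichino \cite{chen-ichino} enter at this point. Since no square root is extracted, the argument retains the field of rationality.

We need non-vanishing quadratic twists of both signs, with prescribed local behaviour. These are produced in Sect.\,\ref{sec:nonvanishing} from Fourier--Jacobi coefficients on $\Mp_4$. Like \cite{bhagwat-raghuram}, we rely on Arthur's classification \cite{arthur}, both directly and through the work of Gan and Ichino \cite{gan-ichino}.

\tableofcontents

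\section{Preliminaries on the cohomology of the Siegel threefold}

\subsection{The groups and their Fourier coefficients}
Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. We define $\GSp_4$ by the matrix $\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$, and write $\nu$ for its similitude character. Put $\Gamma=\Sp_4(\Z)$ and
$$
\bn(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\quad
\bmm(A)=\begin{pmatrix}A&0\\0&{}^t\!A^{-1}\end{pmatrix},\quad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\in\GL_2 .
$$
Put also $t(a)=\diag(a,a,1,1)$. In the copy of $\SL_2$ acting on the second and fourth coordinates, let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\bar u(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$. We identify ${\rm U}(2)$ with a subgroup of $\Sp_4(\R)$ by $A+iB\mapsto\left(\begin{smallmatrix}A&B\\-B&A\end{smallmatrix}\right)$.

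A binary form $T=[a,b,c]$ is identified with $\left(\begin{smallmatrix}a&b/2\\b/2&c\end{smallmatrix}\right)$. We put $\disc T=b^2-4ac$, $T[A]={}^t\!ATA$ and $T_0=[0,1,0]$. For a cusp form $\varphi$ on $\GSp_4$ or $\Mp_4$, and $d\in\Q^\times$, define
\begin{align*}
\varphi_T(g)&=\int_{\Sym_2(\Q)\backslash\Sym_2(\A)}\varphi(\bn(X)g)\,\bar\psi(\tr TX)\,dX,\\
W_d(\varphi)(g)&=\int_{\Q\backslash\A}\varphi_{\diag(0,d)}(\bmm(u(x))g)\,\bar\psi(x)\,dx .
\end{align*}
We call $W_d$ the Whittaker coefficient of index $d$. For rational $A$ we have $\varphi_T(\bmm(A)g)=\varphi_{T[A]}(g)$. Novodvorsky's unfolding \cite{novodvorsky} reads
\begin{equation}\label{eqn:novo}
\varphi_{T_0}(g)=\int_\A\ \sum_{d\in\Q^\times}W_d(\varphi)(\bar u(y)wg)\,dy .
\end{equation}
It uses only unipotent and rational elements, so it is valid on $\Mp_4$ as well. From $\bar u(y)w=w\,\bn(\diag(0,-y))$ one finds, for any Whittaker function $W$, that
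\begin{equation}\label{eqn:commute}
W\bigl(\bar u(y)\,w\,\bmm(u(c))\,g\bigr)=\psi(cy)\,W(\bar u(y)wg).
\end{equation}
On $\GSp_4$ this remains true with $t(a)$ inserted on the left of both arguments.

\subsection{The automorphic representations}
Let $\Pi_1$ be the cuspidal representation of ${\rm PGSp}_4(\A)$ generated by $F$. It is tempered \cite{weissauer}, and it transfers to a cuspidal representation $\Pi$ of $\GL_4(\A)$ of symplectic type. There is a globally generic cuspidal representation $\Pi_2$ with the same transfer and the same finite part \cite{pss}. By \cite{arthur}, $\Pi_1$ and $\Pi_2$ occur with multiplicity one, and no other cuspidal representation has this finite part.

Restricted to $\Sp_4(\R)$, the representation $\Pi_{j,\infty}$ is the sum of a discrete series representation $\cD_j$ and its conjugate. The lowest ${\rm U}(2)$-type of $\cD_1$ is $(k,k)$, and that of $\cD_2$ is $(k,2-k)$. We have $L(k-1,F,\xi)=L(\frac12,\Pi\otimes\xi)$ and $\varepsilon(\frac12,\Pi)=(-1)^k=1$. For the archimedean factors, and $\chi$ quadratic,
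\begin{equation}\label{eqn:gamma}
L_\infty(\tfrac12,\Pi\otimes\chi)\in\pi^{-k}\,\Q_{>0},\qquad L_\infty(1,\Pi_j,\Ad)\in\pi^{1-4k}\,\Q_{>0}.
\end{equation}
We abbreviate $L(1,\Pi_j,\Ad)$ to $L_\Ad$.

\subsection{The motive and its periods}\label{sec:motive}
Let $\mathcal A_2$ be the moduli stack of principally polarised abelian surfaces over $\Q$, and $\mathcal H^1$ the first cohomology of the universal surface. Let $\V\subset\Sym^{k-3}(\wedge^2\mathcal H^1)$ be the local system of highest weight $(k-3,k-3)$. We let $M$ be the $F$-isotypic part of $H^3_c(\mathcal A_2,\V)\otimes E$, regarded as a system of realisations. It has rank $4$, it maps isomorphically to the $F$-part of $H^3$, and $F$ does not occur in other degrees; see \cite[Ch.\,VI]{faltings-chai} and \cite{weissauer}.

Cup product gives an alternating form $\langle\ ,\ \rangle:M_B\times M_B\to E$ which, up to a global sign, polarises the Hodge structure. The Frobenius $F_\infty$ changes the sign of this form. The form $(2\pi i)^{3-2k}\langle\ ,\ \rangle$ is $E$-valued on $M_\dR$.

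Let $H^\pm$ be the $\pm1$-eigenspace of $F_\infty$ in the dual of $M_B$. Take an $E$-basis $\gamma_1,\gamma_2$ of $H^\pm$ and an $E$-basis $\omega_1,\omega_2$ of $F^{k-1}M_\dR$. By Poincar\'e duality, the definition in \cite[1.7]{deligne} becomes
\begin{equation}\label{eqn:periods}
c^\pm=(2\pi i)^{4-2k}\,p^\pm,\qquad p^\pm=\det\bigl(\gamma_i(\omega_j)\bigr)\in(E\otimes\C)^\times .
\end{equation}
These are well defined up to $E^\times$. They are real, because $F_\infty\omega_j=\bar\omega_j$.

We treat all the conjugates ${}^\iota F$ simultaneously and suppress $\iota$. Thus each number attached to $F$ is an element of $E\otimes\C=\prod_\iota\C$. We write $x\sim y$ if $x/y$ is an element of $\Q(i)^\times$ which does not depend on $\iota$.

\section{Discrete series representations and cohomology classes}

\subsection{Whittaker functions}
Let $\tau$ be the lowest ${\rm U}(2)$-type of $\cD_2$. Choose a basis $v_0,\dots,v_{2k-2}$ of $\tau$ such that the polynomial
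$$
v(z)=\sum_l\binom{2k-2}{l}z_1^{\,l}z_2^{2k-2-l}\,v_l\qquad(z\in\C^2)
$$
satisfies $\kappa\cdot v(z)=\det(\kappa)^k\,v(\bar\kappa z)$ for $\kappa\in{\rm U}(2)$. Then $v_l$ has weight $(k-l,2-k+l)$. The $\SO(2)$-invariant line is spanned by
$$
v^\circ=\sum_{m=0}^{k-1}\binom{k-1}{m}v_{2m}.
$$

For a smooth vector $v\in\cD_j$, let $\Phi_v\in\Pi_j$ be the corresponding form of level one. Let $W^{(l)}(a_1,a_2)$ be the value of $W_1(\Phi_{v_l})$ at the archimedean element $\bmm(\diag(a_1,a_2))$, where $a_1,a_2>0$.

\begin{lemma}\label{lem:whittaker}
After scaling the basis, we have
\begin{multline*}
W^{(l)}(a_1,a_2)=\Bigl(\frac i2\Bigr)^{l}e^{-2\pi a_2^2}\iint(4\pi^3a_1^2)^{\frac{k+1-l-s_1}2}(4\pi a_2^2)^{\frac{2-k+l-s_2}2}\,\frac{\Gamma(s_1+l)}{\Gamma(s_1)}\\
\times\Gamma\Bigl(\frac{s_1+s_2+2k-3}2\Bigr)\Gamma\Bigl(\frac{s_1+s_2+1}2\Bigr)\Gamma\Bigl(\frac{s_1}2\Bigr)\Gamma\Bigl(\frac{-s_2}2\Bigr)\frac{ds_1\,ds_2}{(2\pi i)^2},
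\end{multline*}
on vertical lines with $\Re s_1>0>\Re s_2$ and $\Re(s_1+s_2)>-1$. The representation $\cD_2$ has no Whittaker functional of negative index.
\end{lemma}

\begin{proof}
The case $l=0$ and the last assertion are due to Oda \cite{oda} and Moriyama \cite{moriyama}. With this scaling, $\bar\Phi_{v_0}$ is the normalised form of \cite[Sect.\,1.1]{chen-ichino}.

For a symmetric matrix $S$ put $X(S)=\frac12\left(\begin{smallmatrix}S&-iS\\-iS&-S\end{smallmatrix}\right)\in\p^-$. Let $e_{ij}$ be the matrix units, and put $X_{11}=X(e_{11})$ and $X_{12}=\frac12X(e_{12}+e_{21})$. Of the three constituents of $\p^-\otimes\tau$, only the largest one, $(k,-k)$, occurs in $\cD_2$. Hence $X_{11}v_{l-1}=X_{12}v_l$. The element $e_{12}$ of $\mathfrak u(2)_\C=\mathfrak{gl}_2(\C)$ sends $v_l$ to $-l\,v_{l-1}$. The Iwasawa decomposition therefore turns this relation into
$$
\bigl(a_1\partial_{a_1}-(k-l+1)\bigr)W^{(l-1)}=2\pi i\,\frac{a_1}{a_2}\,W^{(l)}+l\,W^{(l-1)}.
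$$
The formula follows by induction on $l$.
\end{proof}

\subsection{Two archimedean integrals}
Let $W^\circ(a_1,a_2)$ be the Whittaker function of the vector $wv^\circ$.

\begin{lemma}\label{lem:arch}
\begin{enumerate}
\item[(i)] There is $r\in\Q^\times$ such that, for $\Re\sigma\gg0$,
$$
\iint W^\circ(a_1,a_2)\,a_1^{\sigma-1}a_2^{-\sigma-1}\,d^\times a_1\,d^\times a_2=r\,\pi^{3/2}(2\pi)^{1-\sigma}\,\Gamma(\sigma+k-1).
$$
\item[(ii)] We have
$\displaystyle\iint W^{(k-1)}(a_1,a_2)\,e^{-2\pi a_2^2}\,(a_1a_2)^{-1}\,d^\times a_1\,d^\times a_2\ \sim\ \pi^{5/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The element $w$ corresponds to $\diag(1,i)\in{\rm U}(2)$. Hence
$$
W^\circ=\pm\sum_m(-1)^m\binom{k-1}mW^{(2m)}.
$$
In the $m$-th term, the integral over $a_1$ sets $s_1=\sigma+k-2m$. Put $B_0=(\sigma+k+1)/2$ and $B=B_0-m$. After the integral over $a_2$, and with $t=s_2/2$, we meet the Barnes integral
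\begin{multline*}
\int\Gamma(B+k-2+t)\,\Gamma(B+t)\,\Gamma(-t)\,\Gamma(1-B-t)\,2^{-t}\frac{dt}{2\pi i}\\
=\Gamma(B)\Gamma(k-1)\int_0^1x^{B+k-3}\Bigl(1-\frac x2\Bigr)^{-B}dx .
\end{multline*}
The two sides are Barnes's and Euler's integrals for the same multiple of ${}_2F_1(B+k-2,B;B+k-1;\frac12)$. By the duplication formula,
$$
\frac{\Gamma(s_1+2m)}{\Gamma(s_1)}\,\Gamma\Bigl(\frac{s_1}2\Bigr)\Gamma(B)=2^{1-s_1}\sqrt\pi\,\Gamma(\sigma+k).
$$
Up to a non-zero rational constant, the integral in (i) is therefore
$$
(4\pi^3)^{\frac{1-\sigma}2}(2\pi)^{\frac{\sigma+1}2}2^{-\sigma}\sqrt\pi\,\Gamma(\sigma+k)
\int_0^1\frac{x^{B_0+k-3}}{(1-x/2)^{B_0}}\sum_m\binom{k-1}m\Bigl(\frac{2-x}x\Bigr)^mdx .
$$
The sum equals $(2/x)^{k-1}$, and $\int_0^1x^{B_0-2}(1-x/2)^{-B_0}dx=2^{B_0-1}/(B_0-1)$. This gives (i).

(ii) Here $s_1=1$, and the integral over $a_2$ gives $\sqrt\pi\,\Gamma(-s_2/2)$. Up to $\Q(i)^\times$ we obtain
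$$
\pi^{5/2}\int\Gamma(k-1+t)\Gamma(1+t)\Gamma(-t)^2\frac{dt}{2\pi i}=\pi^{5/2}\,\frac{\Gamma(k-1)^2}{\Gamma(k)},
$$
by Barnes's first lemma.
\end{proof}

\subsection{The holomorphic class and the generic class}
Scale $F=\sum a(T)e^{2\pi i\tr TZ}$ so that all $a(T)$ lie in $E$. By the $q$-expansion principle,
$$
\omega_F=(2\pi i)^{2k-3}F(Z)\,(dz_1\wedge dz_2)^{\otimes(k-3)}\,dZ
$$
is an $E$-basis of $F^{2k-3}M_\dR$. With $\|F\|^2=\int|F|^2\det Y^{k-3}\,dX\,dY$ we have
\begin{equation}\label{eqn:normF}
\langle\omega_F,\bar\omega_F\rangle\sim\pi^{4k-6}\,\|F\|^2 .
\end{equation}

At the point $Z=i1_2$, the tangent space $\p$ and the fibre of $\V$ have rational structures, and their ${\rm U}(2)$-types are defined over $\Q(i)$. Give $\tau$ the $\Q(i)$-structure spanned by the $v_l$. The relative Lie algebra cohomology of $\cD_2\otimes\V$ is the line ${\rm Hom}_{{\rm U}(2)}(\wedge^3\p\otimes\V^\vee,\tau)$; see \cite[II.5]{borel-wallach}. Fix a $\Q(i)$-rational generator. Through $v\mapsto\Phi_v$ it gives a harmonic form $\omega_W$, whose class spans $M^{k-1,k-2}$.

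Chen and Ichino \cite[Thm.\,1.1]{chen-ichino} proved that the squared Petersson norm of $\Phi_{v_0}$, for the Tamagawa measure, is a positive rational multiple of $\pi^{4k}L_\infty(1,\Pi_2,\Ad)L_\Ad$; the multiple depends only on $k$. Siegel's volume of $\mathcal A_2(\C)$ lies in $\pi^3\Q^\times$. By \eqref{eqn:gamma} and Schur orthogonality,
\begin{equation}\label{eqn:normW}
\langle\omega_W,\bar\omega_W\rangle\sim\pi^4L_\Ad,\qquad L_\Ad>0 .
\end{equation}

\section{Modular symbols and Fourier coefficients}

\subsection{The cycles}
Let $X\in\Sym_2(\Q)$. The polynomial $\det(Z-X)$ is the period of $dz_1\wedge dz_2$ over a rational isotropic class. Hence $\det(Z-X)^{k-3}$ defines a rational flat section of $\V^\vee$. Put it on the submanifold $\{X+iY:Y>0\}$, and divide by the stabiliser in $\SL_2(\Z)$ of $X$ modulo $\Sym_2(\Z)$. The result is a locally finite $3$-cycle \cite{ash}, on which rapidly decreasing closed forms may be integrated \cite{borel}. It defines a rational linear form on $M_B$. The involution $F_\infty$ is induced by $Z\mapsto-\bar Z$, and takes the cycle for $X$ to the cycle for $-X$.

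Write $Y=g\,{}^t\!g$ with $g\in\GL_2(\R)^+$, and let $dg=\det Y^{-3/2}dY$. For $\omega=\omega_F$ or $\omega_W$, the integrand has the form
$$
\Phi_{v_\omega}(\bn(X)\bmm(g))\,(\det g)^{k-3}\,dg,
$$
where $v_\omega$ is an $\SO(2)$-invariant vector in the lowest ${\rm U}(2)$-type.

\begin{lemma}\label{lem:vector}
For $\omega=\omega_W$ we have $v_\omega\in\Q(i)^\times v^\circ$.
\end{lemma}

\begin{proof}
Only $v_\omega\neq0$ needs proof. Use the model $\SO(3,2)$, in which $\p=\R^3\otimes\R^2$. The flat section is $(x+y)^{k-3}$ for an isotropic vector $x+y$ with $x\in\R^3$ and $y\in\R^2$. The tangent space of the cycle is spanned by $x\otimes y$ and $x^\perp\otimes y^\perp$. Its top exterior power has a non-zero component of type $(3,-1)$, given by the trace-free part of $x\otimes x$. The vector $(x+y)^{k-3}$ has a non-zero component of type $(k-3,3-k)$, given by the harmonic part of $x^{k-3}$. The cocycle defining $\omega_W$ is the projection onto the Cartan product $\tau$ of these two types. A Cartan product of non-zero vectors is non-zero.
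\end{proof}

\subsection{Genus characters}\label{sec:genus}
Throughout, $D$ denotes a fundamental discriminant with $D\equiv1\pmod 8$. We allow $D=1$, and $\chi_D$ is the associated quadratic character. For an integral form $T$ with $D\mid\disc T$, put $\chi_D(T)=\prod_{p\mid D}\bigl(\frac{r_p}p\bigr)$. Here $r_p$ is a value of $T$ prime to $p$, and the factor is $0$ if $T\equiv0\pmod p$. For an integer $n\neq0$ define
\begin{equation}\label{eqn:C}
C_D(n,\omega)=\sum_{\substack{T\bmod\SL_2(\Z)\\ \disc T=nD}}\chi_D(T)\int_{\Gamma_T\backslash\GL_2(\R)^+/\SO(2)}(\Phi_{v_\omega})_T(\bmm(g))\,(\det g)^{k-3}\,dg,
\end{equation}
where $\Gamma_T$ is the stabiliser of $T$ in $\SL_2(\Z)$.

By a \emph{cut-off} around an integer $n_0\neq0$ we mean the characteristic function $h$ of a set $\{n\in\Z:n/n_0\in\Z_p^{\times2}\text{ for all }p\leq P\}$, with $P\geq2$. As $P\to\infty$ it tends pointwise to the characteristic function of $\{n_0\}$.

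\begin{proposition}\label{prop:symbols}
The series $\sum_nC_D(n,\omega)$ converges absolutely. For each cut-off $h$ there is $\gamma_{h,D}\in\sqrt D\cdot H^{\chi_D(-1)}$ such that
$$
\gamma_{h,D}(\omega)=\sum_nh(n)\,C_D(n,\omega)\qquad(\omega=\omega_F,\ \omega_W).
$$
\end{proposition}

\begin{proof}
Let $\delta=\det g$, and let $y$ be the imaginary part of the point of the standard fundamental domain equivalent to $g\cdot i$. Rapid decrease and integration by parts give, for every $B$,
$$
(\Phi_v)_T(\bmm(g))\ll(1+\|T[g]\|)^{-B}(1+\delta y)^{-B}.
$$
The lattice of all $T[g]$ has successive minima of size $\delta/y$, $\delta$ and $\delta y$. So the sum over $T$ is $\ll(1+y/\delta)(1+1/\delta)^2(1+\delta y)^{-B}$. This is integrable against $\delta^\sigma\,d^\times\delta\,dy/y^2$ for $\sigma>3$, in particular for $\sigma=k-3$.

Let $f(T)=\chi_D(T)\,h(\disc T/D)$ if $D\mid\disc T$, and $f(T)=0$ otherwise. This function is periodic and $\SL_2(\Z)$-invariant, and $f(aT)=\chi_D(a)f(T)$ for $a$ prime to the period. Write $f(T)=\sum_X\hat f(X)e^{2\pi i\tr TX}$, a finite sum over $\Sym_2(\Q/\Z)$. Then $\hat f(X)\in\sqrt D\,\Q$ and $\hat f(-X)=\chi_D(-1)\hat f(X)$. Let $\gamma_{h,D}$ be the sum, over the $\SL_2(\Z)$-orbits of $X$, of $\hat f(X)$ times the cycle for $X$. Inserting the Fourier expansion and unfolding gives the formula.
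\end{proof}

\subsection{Two coefficients}
Let $D_1>0>D_2$ be coprime discriminants as above. Put $\chi_j=\chi_{D_j}$ and $L_j=L(\frac12,\Pi\otimes\chi_j)\in\R$. The two genus characters agree on positive forms of discriminant $D_1D_2$. So we may put
$$
A=C_{D_1}(D_2,\omega_F)=C_{D_2}(D_1,\omega_F).
$$
Siegel's gamma integral gives
\begin{equation}\label{eqn:A}
A=r\,\pi\,|D_1D_2|^{3/2-k}R,\qquad R=\sum_{T}\chi_{1}(T)\,\frac{a(T)}{|\Gamma_T|}\in E,
\end{equation}
with $r\in\Q^\times$ depending only on $k$. The sum runs over the classes of positive forms of discriminant $D_1D_2$. The refined B\"ocherer conjecture, proved by Furusawa and Morimoto \cite{fm} with the local constants of \cite{dpss}, says by \eqref{eqn:gamma} that
\begin{equation}\label{eqn:bocherer}
R^2/\|F\|^2=r'\,\pi^{2k-1}L_1L_2/L_\Ad,
\end{equation}
with $r'\in\Q_{>0}$ depending only on $k$ and $D_1D_2$.

\begin{definition}\label{def:admissible}
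The pair $(D_1,D_2)$ is admissible if $L_1L_2\neq0$ for one embedding $\iota$.
\end{definition}

For an admissible pair $R\neq0$. Hence $A\neq0$ and $L_1L_2>0$ for \emph{every} $\iota$. The sign in the next proposition will be essential.

\begin{proposition}\label{prop:split}
There is $\epsilon\in\Q(i)^\times$, depending only on $k$, such that for every $D$
$$
C_D(D,\omega_W)=\chi_D(-1)\,r_D\,\epsilon\,\pi^{11/2-k}\,L(\tfrac12,\Pi\otimes\chi_D),
$$
where $r_D\in\Q_{>0}$ depends only on $D$ and $k$.
\end{proposition}

\begin{proof}
By Lem.\,\ref{lem:vector} we may work with $\Phi=\Phi_{v^\circ}$. Replace the exponent $k-3$ in \eqref{eqn:C} by a variable $\sigma$. The result is holomorphic for $\Re\sigma>3$, and we compute it for $\Re\sigma\gg0$.

Put $N=|D|$ and $\chi=\chi_D$. The classes of discriminant $N^2$ are represented by the forms $[0,N,x]=T_0[A_x]$, where $A_x=\left(\begin{smallmatrix}N&x\\0&1\end{smallmatrix}\right)$ and $x$ runs modulo $N$. Their genus character is $\chi(x)$. For $x$ prime to $N$ we have $A_x=\diag(x,1)A_1\diag(x,1)^{-1}$.

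Let $g_N$ be the finite ad\`ele equal to $\bmm(A_1)$ at $p\mid N$ and to $1$ elsewhere, and put $t'(a)=\diag(a,1,1,a)=w^{-1}t(a)w$. Substitute $g\mapsto A_x^{-1}g$, and use the coordinates $g=\diag(t,t^{-1})\,u(c)\diag(\rho,1)$. The sum over $x$ and the integral over $t$ combine into an integral over id\`eles. Up to a positive rational factor we get
$$
N^{-\sigma}\int_0^\infty\!\!\int_\R\ \int_{\Q^\times\backslash\A^\times}\Phi_{T_0}\bigl(t'(a)\,g_N\,\bmm(u(c)\diag(\rho,1))\bigr)\chi(a)\,d^\times a\ dc\ \rho^{\sigma-1}d^\times\rho .
$$
By \eqref{eqn:novo} the inner integral is Novodvorsky's zeta integral at the centre. It is the product, in the sense of analytic continuation, of the absolutely convergent local integrals
$$
B_v(g)=\int_{\Q_v^\times}\int_{\Q_v}W_v(t(a)\bar u(y)wg)\,\chi_v(a)\,|a|^{-1}\,dy\,d^\times a .
$$
For $p\nmid N$ we have $B_p(1)=L(\frac12,\Pi_p\otimes\chi_p)$; see \cite{novodvorsky}, \cite{takloo}.

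Let $p\mid N$. Since $A_1=u(1)\diag(N,1)$, formula \eqref{eqn:commute} shows that the integrand of $B_p(\bmm(A_1))$ is
$$
\psi_p(y)\,W_p\bigl(t(a)\,\bmm(\diag(N,1))\,\bar u(y)\bigr)\,\chi_p(a)\,|a|^{-1}.
$$
For $|y|\leq1$ the integral over $a$ vanishes, because $\chi_p$ is ramified. For $|y|>1$ the Whittaker function equals $\psi_p(a/y)\,W_p(\diag(aN,a/y,N^{-1},y))$. Its support forces $|y|=p$, and the integral over $a$ then forces $|a|=p^2$. The torus element now has Whittaker value $1$. The integrals over $a/y$ and over $y$ each contribute the Gauss sum $G_p=\sum\chi_p(z)\psi_p(z)$, taken over $z\in p^{-1}\Z_p^\times/\Z_p$. Hence
$$
B_p(\bmm(A_1))=\frac{G_p^2}{p^2(p-1)}=\frac{\chi_p(-1)}{p(p-1)}.
$$
The product of these signs is $\chi_D(-1)$.

At the real place only $a>0$ contributes, by the last assertion of Lem.\,\ref{lem:whittaker}. By \eqref{eqn:commute} and Fourier inversion, the integral over $c$ sets $y=0$. What remains is a positive rational multiple of the integral in Lem.\,\ref{lem:arch}(i), which does not involve $D$. Now put $\sigma=k-3$.
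\end{proof}

\section{Theta lifts and the exchange of the two classes}

\subsection{Cusp forms on $\Mp_4$}\label{sec:mp}
Let $V$ be the space of triples $(T,\alpha,\beta)$, where $T$ is a binary form, with the quadratic form $q=\disc T-4\alpha\beta$. Let $\Lambda$ be its lattice of integral points, and $e=(0,0,1)$. We identify ${\rm PGSp}_4$ with $\SO(V)$ in such a way that
\begin{gather*}
\bn(X)(T,0,\beta)=(T,0,\beta-\tr TX),\\
\bmm(A)(T,0,\beta)=\det A\cdot(T[A^{-1}],0,\beta).
\end{gather*}
The spinor norm is then $\nu$ modulo squares. Put $\psi^D(x)=\psi(x/D)$. We use the following facts about the dual pair $(\SO(V),\Mp_4)$.

\begin{enumerate}
\item[(a)] The $\psi^D$-lift $\tP_p$ of $\Pi_{j,p}\otimes(\chi_D\circ\nu)$ is an irreducible principal series representation which does not depend on $D$ \cite{gan-savin}. For odd $p$ it has a unique $\Sp_4(\Z_p)$-fixed line.

\smallskip
\item[(b)] The $\psi$-lifts $\tP^+_\infty$ of $\Pi_{2,\infty}$ and $\tP^-_\infty$ of $\Pi_{1,\infty}$ are the two generic discrete series representations with the appropriate infinitesimal character. They are interchanged when $\psi$ is replaced by $\bar\psi$ \cite{adams-barbasch}. The representation $\tP_\infty^\pm$ has a Whittaker functional of index $d$ exactly when $\pm d>0$.

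\smallskip
\item[(c)] Since $\varepsilon(\frac12,\Pi)=1$, each of the representations $\tP^\pm=\tP_\infty^\pm\otimes\bigotimes_p\tP_p$ occurs exactly once in the discrete spectrum. This is \cite[Thm.\,1.4]{gan-ichino}, whose hypothesis on non-split orthogonal groups is supplied by \cite{ishimoto}. Being tempered at infinity, $\tP^\pm$ is cuspidal \cite{wallach}.

\smallskip
\item[(d)] If $W_d$ does not vanish on $\tP^\pm$, then $L(\frac12,\Pi\otimes\chi_d)\neq0$; see \cite{furusawa} and \cite[Ch.\,11]{grs}.
\end{enumerate}

\subsection{A twisted theta kernel}
We define a Schwartz function $\phi_D=\bigotimes\phi_{D,p}$ on $V(\A_f)^2$. For $p\nmid D$ it is the characteristic function of $\Lambda_p^2$. For $p\mid D$ it is given by the next lemma.

\begin{lemma}\label{lem:kernel}
Let $p\mid D$. The functions on $(\Lambda_p/p\Lambda_p)^2$ which transform under $\GSp_4(\Z_p)$ by $\chi_{D,p}\circ\nu$ form a line. This line is fixed by $\Sp_4(\Z_p)$ in the Weil representation for $\psi^D$. It has a generator $\phi_{D,p}$ whose value at $(e,(T,0,\beta))$, for $p\mid\disc T$, is the $p$-factor of $\chi_D(T)$.
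\end{lemma}

\begin{proof}
Work over $\mathbb F_p$. If a pair of vectors does not span a totally isotropic plane, then its orthogonal complement contains a non-degenerate plane. The spinor norm is then non-trivial on its stabiliser, so such a function vanishes at that pair. The pairs spanning a totally isotropic plane form one orbit, with unipotent stabiliser. This proves the first assertion.

The space of functions on $(\Lambda_p/p\Lambda_p)^2$ is stable under $\Sp_4(\Z_p)$, hence so is our line. The action is trivial because $\Sp_4(\Z_p)$ is perfect. Finally, $\diag(A,\det A\cdot{}^t\!A^{-1})$ fixes $e$, has similitude $\det A$, and sends $T$ to $\det A\cdot T[A^{-1}]$. These elements act transitively on the non-zero degenerate forms, which gives the last assertion.
\end{proof}

For $\phi\in\mathcal S(V(\R)^2)$ and a smooth vector $v\in\cD_j$, let $\theta_{j,D}(\phi,v)$ be the $\psi^D$-lift of $\Phi_v\cdot(\chi_D\circ\nu)$ formed with $\phi\otimes\phi_D$. It is cuspidal, since a non-zero lift to $\Mp_2$ would contradict the temperedness of $\Pi_j$. By Howe duality and (a)--(c), for $D_1>0>D_2$,
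\begin{equation}\label{eqn:same}
\theta_{2,D_1},\ \theta_{1,D_2}\ \text{ take values in }\tP^+,\qquad
\theta_{1,D_1},\ \theta_{2,D_2}\ \text{ take values in }\tP^- .
\end{equation}
Moreover, the finite components of all these lifts lie on one line. At an odd prime it is the spherical line. At the prime $2$, the number $D$ is the square of a unit. Scaling by that unit identifies the Weil representations for $\psi^D$ and $\psi$, and fixes the characteristic function of $\Lambda_2^2$.

\subsection{The exchange}

\begin{theorem}\label{thm:exchange}
Let $(D_1,D_2)$ be admissible. There are $a,b\in(E\otimes\C)^\times$ such that, for all $n\neq0$,
$$
C_{D_1}(n,\omega_W)=a\,C_{D_2}(n,\omega_F),\qquad C_{D_1}(n,\omega_F)=b\,C_{D_2}(n,\omega_W).
$$
\end{theorem}

\begin{proof}
Fix $\iota$. For a non-degenerate integral form $T$, choose $g_T\in\GL_2(\R)^+$ such that $T_*=T[g_T]$ is one of $T_0$, $\frac12\,1_2$, $-\frac12\,1_2$. Then $\det g_T=|\disc T|^{-1/2}$. The map
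$$
v\ \longmapsto\ \int_{\Gamma_T\backslash\SO(T)(\R)}(\Phi_v)_T(\bmm(t\,g_T))\,dt
$$
is a continuous Bessel functional on $\cD_j$ of type $T_*$, with trivial character on $\SO(T_*)$. The measure is transported from a fixed one on $\SO(T_*)(\R)$.

Apply the uniqueness of Bessel models \cite{jsz} to $\Pi_{j,\infty}$. For each sign $\varsigma$ of the discriminant, $\cD_j$ has at most one such functional $\ell_{j,\varsigma}$ up to scalars, and in the definite case it belongs to only one of the two types. Write the map above as $\beta_j(T)\,\ell_{j,\varsigma}$, with $\beta_j(T)=0$ if there is no such functional. Put
$$
B_{j,D}(n)=\sum_{\substack{T\bmod\SL_2(\Z)\\ \disc T=nD}}\chi_D(T)\,\beta_j(T).
$$
Let $\omega=\omega_F$ if $j=1$ and $\omega=\omega_W$ if $j=2$. By \eqref{eqn:C},
\begin{equation}\label{eqn:CB}
C_D(n,\omega)=I\cdot|n|^{-(k-3)/2}B_{j,D}(n),
\end{equation}
where $I$ depends on $j$, $D$ and the sign of $n$, but not otherwise on $n$.

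We now compute $W_n(\theta_{j,D}(\phi,v))$ on $\Mp_4(\R)$; this is a classical form of Furusawa's calculation \cite{furusawa}. The pairs $(x_1,x_2)\in\Lambda^2$ which contribute satisfy $q(x_1)=0$, $x_1\perp x_2$ and $q(x_2)=nD$. The remaining integration replaces $x_2$ by $x_2+xx_1$ and integrates against $e^{-2\pi ix}$. It kills the terms with $x_1=0$. Modulo $\Gamma$ we may then take $x_1=re$ with $r\geq1$, and $x_2=(T,0,\beta)$ with $\disc T=nD$. The sum over $\beta$ has period $1/r$ in $x$, so only $r=1$ survives. In that case the sum over $\beta$ and the integral over $x$ combine into
$$
\hat\phi(h;T)=\int_\R\phi\bigl(h^{-1}e,\,h^{-1}(T,0,\beta)\bigr)\,e^{-2\pi i\beta}\,d\beta,
$$
with weight $\chi_D(T)$ by Lem.\,\ref{lem:kernel}.

We have $\hat\phi(\bn(X)h;T)=e^{2\pi i\tr TX}\hat\phi(h;T)$. So the integral over $X$ extracts the coefficient $(\Phi_v)_{-T}$. Replacing $T$ by $-T$ costs only the constant $\chi_D(-1)$. Next, $\bmm(g_T)^{-1}$ sends $e$ to $|nD|^{1/2}e$ and $(T,0,0)$ to $|nD|^{1/2}(T_*,0,0)$. The dilation by $|n|^{1/2}$ is the action of $\bmm(|n|^{1/2}1_2)\in\Mp_4(\R)$, up to a power of $|n|$. Define $w_n(\varphi)=W_n(\varphi)(\bmm(|n|^{-1/2}1_2))$. We arrive at
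\begin{equation}\label{eqn:WB}
w_n\bigl(\theta_{j,D}(\phi,v)\bigr)=|n|^{-5/2}\,B_{j,D}(n)\,J(\phi,v),
\end{equation}
where $J$ again depends only on $j$, $D$ and the sign of $n$.

Here $J$ is the integral of $\ell_{j,\varsigma}(hv)$ against the partial Fourier transform of a dilate of $\phi$, over the quotient of $\Sp_4(\R)$ by the Bessel subgroup. The orbit of $(e,(\pm T_*,0,0))$ is locally closed. Taking $\phi$ of small support, we see that $J\neq0$ whenever $\ell_{j,\varsigma}\neq0$.

By admissibility, Prop.\,\ref{prop:split} and \eqref{eqn:CB}, the numbers $B_{2,D_1}(D_1)$ and $B_{1,D_2}(D_1)$ are non-zero, and so are the corresponding constants $I$. Thus $\theta_{2,D_1}$ and $\theta_{1,D_2}$ are non-zero. By \eqref{eqn:same} and the remark following it, each has dense span in the same copy of $\tP_\infty^+$.

For $n>0$, formula \eqref{eqn:WB} shows that $w_n$ is a multiple of $w_{D_1}$ on this copy, and it computes the multiple in two ways. Therefore
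$$
B_{2,D_1}(n)/B_{2,D_1}(D_1)=B_{1,D_2}(n)/B_{1,D_2}(D_1).
$$
For $n<0$ we have $B_{1,D_2}(n)=0$, since $F$ has no indefinite Fourier coefficient. Then $w_n=0$ on this copy, and so $B_{2,D_1}(n)=0$. With \eqref{eqn:CB} this proves the first identity. The second follows in the same way from $\tP^-$, starting from $n=D_2$.
\end{proof}

\section{Non-vanishing of quadratic twists}\label{sec:nonvanishing}

\begin{proposition}\label{prop:nonvanishing}
Let $S$ be a finite set of primes containing $2$. There is an admissible pair $(D_1,D_2)$ such that $D_1$ and $D_2$ are squares in $\Q_p$ for all $p\in S$.
\end{proposition}

We follow Howe's method \cite{howe} to find a Fourier coefficient on $\Mp_4$ which is split locally at $S$ and at infinity. A Fourier--Jacobi coefficient then allows us to replace it by one which is split over $\Q$.

We use these facts about cuspidal representations of $\SL_2(\A)$ (\cite{labesse-langlands}, \cite{ramakrishnan}). Multiplicity one holds. Nearly equivalent representations lie in the same $L$-packet. Each local $L$-packet has exactly one member which is generic for a given character. It follows that a cuspidal representation which is locally generic of index $d$ everywhere is globally generic of index $d$. Indeed, one of its $\GL_2(\Q)$-conjugates is globally generic of index $d$, and that conjugate is isomorphic to it.

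\begin{proof}
Let $\tP$ be either of $\tP^\pm$. We show that $W_d$ is non-zero on $\tP$ for some $d$ which is a square at all $p\in S$. By (b) and (d) of Sect.\,\ref{sec:mp} this gives $D_1$, and then, after adding the primes of $D_1$ to $S$, it gives $D_2$. Suppose to the contrary that $W_d=0$ on $\tP$ for all such $d$.

\smallskip\noindent{\bf Step 1: local vectors.}
Let $p\in S$. Choose $v'\in\tP_p$ on which the Whittaker functional of index $1$ is non-zero, and which transforms by $\psi_p(y)$ under $\bn(\diag(0,y))$ for $y\in p^{-3}\Z_p$. Every Whittaker functional of non-square index kills $\bmm(t1_2)v'$ for all $t$. Put
$$
v''=\int_{p^{-r}\Z_p}\bmm(u(c))\,w^{-1}v'\,dc,
$$
with $r$ so large that $\bar u(p^r\Z_p)$ fixes $v'$. By \eqref{eqn:commute}, every Whittaker functional $W$ of non-square index satisfies
\begin{equation}\label{eqn:kill}
W\bigl(\bar u(y)\,w\,\bmm(o)\,\bn(X)\,v''\bigr)=0\quad\text{for all $y$, $X$ and $o\in\SO(T_0)(\Q_p)$.}
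\end{equation}
For index $1$, on the other hand, $\int W(\bar u(y)wv'')\,dy\neq0$. So $v''$ has non-zero image in the twisted Jacquet module at $T_0$.

Let $K_p$ be a sufficiently small open subgroup of $\GL_2(\Z_p)$, such that $\bmm(K_p)$ fixes $v''$. Convolve $v''$ along $\bn(X)$ with the function whose Fourier transform is the characteristic function of $T_0[K_p]$. We get a non-zero vector $v_p$ which is fixed by $\bmm(K_p)$, satisfies \eqref{eqn:kill}, and has Fourier support in $T_0[K_p]$.

At infinity, take a Whittaker functional $W$ and a vector $v$ with $W(wv)\neq0$. The Fourier transform of $X\mapsto W(w\,\bn(X)v)$ is supported on the forms $[0,1,c]$. Hence a convolution gives a non-zero smooth vector $v_\infty$ whose Fourier support consists of indefinite forms.

Let $\varphi\in\tP$ have these components, and be spherical elsewhere. By \eqref{eqn:novo}, \eqref{eqn:kill} and our assumption,
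\begin{equation}\label{eqn:contra}
\varphi_{T_0}(\bmm(A)g)=0\quad\text{for }A\in\prod_{p\in S}\SO(T_0)(\Q_p)K_p\text{ and $g$ trivial at $S$.}
\end{equation}

By strong approximation, and because arithmetic groups have dense orbits on the real Lagrangian Grassmannian, $\varphi$ does not vanish on the real Siegel parabolic subgroup. After translating $v_\infty$, we thus have $\varphi_T(1)\neq0$ for a rational indefinite $T$ which lies in $T_0[K_p]$ for all $p\in S$. The value $m$ of $T$ at $(1,1)$ is a square at all $p\in S$. Write $T[\gamma]=\diag(m,n)[u(x_0)]$ with $\gamma=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $x_0\in\Q$. Then $-n/m$ is a square at $S$ and at infinity.

\smallskip\noindent{\bf Step 2: a cusp form on $\SL_2$.}
Put $\varphi'=\bmm(\gamma)^{-1}\varphi$. Let $f$ be its Fourier--Jacobi coefficient of index $m$, formed with a Schwartz function $\phi=\bigotimes\phi_v$ in the Weil representation $\omega_m$ of $\Mp_2(\A)$; see \cite{grs}. It is a function on $\SL_2(\Q)\backslash\SL_2(\A)$, and its $d$-th Fourier coefficient is
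\begin{equation}\label{eqn:FJ}
f_d(g)=\int_\A\varphi'_{\diag(m,d)}\bigl(\bmm(u(x))\,g\bigr)\,\overline{\omega_m(g)\phi(x)}\,dx .
\end{equation}
Take $\phi$ concentrated near $x_0$, so that $f_n(1)\neq0$. The coefficient $\varphi'_{\diag(m,0)}$ expands into translates of $W_m(\varphi')$, which is zero. So $f$ is cuspidal. Let $\sigma$ be an irreducible cuspidal representation such that the $\sigma$-component of $f$ has non-zero $n$-th coefficient at $1$.

We claim that $\sigma_v$ is generic of index $-m$ for every $v$. This is clear at $S$ and at infinity. For $p\notin S$ the form $\varphi'$ is spherical, so $\sigma_p$ shares an $\SL_2(\Z_p)$-type with $\bar\omega_{m,p}$. On this type, $u(\Z_p)$ acts through characters $u(b)\mapsto\psi_p(-mx^2b)$. There are two cases.

If one of these characters is non-trivial, then $\sigma_p$ is generic for some index in $-mx^2+\Z_p$, where $mx^2\notin\Z_p$. As $p$ is odd, such an index lies in $-m\,\Q_p^{\times2}$. If all of them are trivial, then the type is trivial. In that case $m$ has even valuation, since otherwise $\omega_{m,p}$ has no fixed vector. Also $\sigma_p$ is spherical, hence generic for every index of even valuation. The claim follows, and so $\sigma$ is globally generic of index $-m$.

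\smallskip\noindent{\bf Step 3: the contradiction.}
Choose $z\in\prod_{p\in S}\Q_p^\times$ with $-mz^2=n$, and put $t_z=\diag(z,z^{-1})$. At $S$, translation by $t_z$ turns the Whittaker functional of index $-m$ into that of index $n$. So the $(-m)$-th coefficient of the $\sigma$-component of $f$ is non-zero at $t_zg$ for some $g$ trivial at $S$. No other cuspidal representation which agrees with $\sigma$ outside $S$ is generic of index $-m$. Hence $f_{-m}(t_zg)\neq0$ for some $g$ trivial at $S$.

Choose $\delta\in\GL_2(\Q)$ with $T_0[\delta]=\diag(m,-m)$. By \eqref{eqn:FJ}, we have $\varphi_{T_0}(\bmm(A)g')\neq0$ for some $g'$ trivial at $S$, where
$$
A=\delta\,\diag(1,z)\,u(x_0)\,\gamma^{-1}\in\prod_{p\in S}\GL_2(\Q_p).
$$
Since $T_0[A]=T$, each $A_p$ lies in ${\rm O}(T_0)(\Q_p)K_p$. The signs of the $z_p$ were arbitrary, so we may arrange that $A_p\in\SO(T_0)(\Q_p)K_p$. This contradicts \eqref{eqn:contra}.
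\end{proof}

\section{The de Rham structure on the generic class}

Fix an admissible pair. Put $N=|D_1D_2|$ and $\cK=\Q(i,\mu_{N^\infty})$. We write $x\approx y$ if $x/y\in(E\otimes\cK)^\times$.

Put $\omega_1=\omega_F$ and complete it to an $E$-basis of $F^{k-1}M_\dR$. Let $\omega_2$ be the $(k-1,k-2)$-component of the second basis vector. Passing to this component does not change the determinants \eqref{eqn:periods}, and we still have $F_\infty\omega_2=\bar\omega_2$. Write $\omega_2=c\,\omega_W$.

The next proposition follows the method of Harris \cite{harris-occult} in the form given in \cite{lpsz}. We go through it in order to fix the power of $\pi$ and the field in our normalisation.

\begin{proposition}\label{prop:deRham}
We have $\langle\omega_2,\bar\omega_W\rangle\approx\pi^{k+1/2}L_1L_2$.
\end{proposition}

\begin{proof}
Let $\underline\omega$ be the Hodge bundle, and $\mathbb L=\Q(-1)$. The space ${\rm gr}^{k-2}M_\dR$ is the $F$-part of $H^2$ of the subcanonical extension of
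$$
\mathcal E=\Sym^{2k-4}\underline\omega\otimes(\det\underline\omega)^{3-k}\otimes\mathbb L^{k-4};
$$
see \cite[Ch.\,VI]{faltings-chai}. The image of $\bar\omega_W$ in it is represented by the same harmonic form \cite{harris-dbar}. This image equals $(2\pi i)^{3-2k}\langle\omega_2,\bar\omega_W\rangle\,\eta$, where $\eta$ is an $E$-basis.

On a product of two modular curves we have $\underline\omega=\underline\omega_1\oplus\underline\omega_2$, and $\mathcal E$ has the summand $\underline\omega_1\otimes\underline\omega_2\otimes\mathbb L^{k-4}$. The corresponding component of $\bar\omega_W$ is a $\Q(i)^\times$-multiple of $\bar\Phi_{v_{k-1}}$.

Let $G_1$ and $G_2$ be holomorphic modular forms of weight one, of level a power of $N$, with Fourier coefficients in $\cK$. Their product is a section of the Serre dual bundle $\underline\omega_1\otimes\underline\omega_2\otimes\mathbb L^{2-k}$. Let $U$ be a $\cK$-linear combination of translations by unipotent elements at the primes dividing $N$. Apply $U$, restrict to the product of the curves, multiply by $G_1G_2$, and take the trace. This is a $\cK$-rational linear form $\lambda$, so $\lambda(\eta)\in E\otimes\cK$. Analytically,
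$$
\lambda(\bar\omega_W)\sim(2\pi i)^{2-k}\int_{\A^\times H(\Q)\backslash H(\A)}(U\bar\Phi_{v_{k-1}})(h)\,G_1(h_1)\,G_2(h_2)\,dh .
$$
Here $H=\GL_2\times_{\det}\GL_2$, and $dh$ comes from the hyperbolic measure. The factor in front is made up of $(2\pi i)^2$ from the differentials on the two Tate curves, $(2\pi i)^{2-k}$ from $\mathbb L^{2-k}$, and $(2\pi i)^{-2}$ from the trace.

Take
$$
G_2=\sum_{(n,N)=1}\ \sum_{d\mid n}\chi_1(d)\chi_2(n/d)\,q^n .
$$
Let $G_1$ be the value at $s=\frac12$ of the Eisenstein series of weight one and character $\chi_1\chi_2$ formed with the following section. It has value $1$ at the identity, it is spherical at $p\nmid N$, and at $p\mid N$ it is supported in a small neighbourhood of the Borel subgroup. By Hecke, $G_1$ is holomorphic, and its coefficients lie in $\cK$ because $L(1,\chi_1\chi_2)\in\pi\,\cK^\times$.

The integral is now Novodvorsky's integral for $\GSp_4\times\GL_2$ (\cite{novodvorsky}, \cite[Sect.\,8]{lpsz}). It unfolds to a product of local integrals of the two Whittaker functions against the section. The primes $p\nmid N$ contribute
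$$
\frac{L^N(\frac12,\Pi\otimes\chi_1)\,L^N(\frac12,\Pi\otimes\chi_2)}{L^N(1,\chi_1\chi_2)}\approx\pi^{-1}L_1L_2 ;
$$
the omitted Euler factors lie in $E^\times$, by temperedness. The real place contributes the complex conjugate of the integral in Lem.\,\ref{lem:arch}(ii).

At $p\mid N$, let $U$ be the average of $\psi_p(x)\,\bmm(u(x))\,\bn(x'(e_{12}+e_{21}))$ over $x,x'\in p^{-r}\Z_p$. When $h_1=\diag(a,1)$, this multiplies the spherical Whittaker function by the characteristic function of the condition that the bottom row of $h_2$ be $\equiv(0,1)\bmod p^r$. The Kirillov function of $G_2$ at $p$ is the characteristic function of $\Z_p^\times$. Take $r$ large, and then the support of the section small. The local integral is then a volume, hence a non-zero rational number independent of $\iota$.

Altogether $\lambda(\bar\omega_W)\approx\pi^{2-k}\,\pi^{3/2}L_1L_2$. This is non-zero for every $\iota$. So $\lambda(\eta)$ is a unit in $E\otimes\cK$, and the proposition follows.
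\end{proof}

\section{Proof of the main theorem on $L$-values}

\subsection{An alternating form on the plus part}
We keep the admissible pair and the classes $\omega_1,\omega_2$. Put $Q_j=\langle\omega_j,\bar\omega_j\rangle$ and $A_j=C_{D_j}(D_j,\omega_2)=c\,C_{D_j}(D_j,\omega_W)$. Write $\gamma_h=\gamma_{h,D_1}$ and $\gamma'_h=\gamma_{h,D_2}$. By Prop.\,\ref{prop:symbols} and Thm.\,\ref{thm:exchange}, with the constants evaluated at $n=D_1$ and $n=D_2$, every cut-off $h$ satisfies
\begin{equation}\label{eqn:ab}
\gamma_h(\omega_2)=a\,\gamma_h'(\omega_1),\quad \gamma_h(\omega_1)=b\,\gamma_h'(\omega_2),\qquad a=\frac{A_1}{A},\quad b=\frac{A}{A_2}.
\end{equation}

\begin{proposition}\label{prop:alternating}
The number $\varkappa=aQ_1/(bQ_2)$ is a negative rational number, independent of $\iota$. Moreover,
$$
p^+\approx A\,Q_2/A_2,\qquad p^-\approx A\,Q_2/A_1 .
$$
\end{proposition}

\begin{proof}
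We have $\varkappa=A_1A_2Q_1/(A^2Q_2)$. The linear forms $\gamma_h$ are real and $F_\infty$-invariant, so $\gamma_h(\omega_2)$ is real. Letting $h$ shrink to $\{D_1\}$, we see that $A_1$ is real. By Prop.\,\ref{prop:split}, $c\epsilon$ is then real, and
$$
A_1A_2=-r_{D_1}r_{D_2}\,|c\epsilon|^2\,\pi^{11-2k}L_1L_2<0 .
$$
The number $A$ is real by \eqref{eqn:A}. By the Hodge--Riemann relations, $i^{2k-3}Q_1$ and $iQ_2$ are real numbers of the same sign. Since $k$ is even, $Q_1/Q_2>0$. Hence $\varkappa<0$.

By \eqref{eqn:normW} we have $Q_2\sim|c|^2\pi^4L_\Ad$. Together with \eqref{eqn:normF}, \eqref{eqn:A} and \eqref{eqn:bocherer} this gives
$$
\frac{A_1A_2}{Q_2}\ \sim\ \pi^{7-2k}\,\frac{L_1L_2}{L_\Ad}\ \sim\ \frac{A^2}{Q_1}.
$$
So $\varkappa\sim1$. Being real, it is rational.

Take cut-offs $h$ around $D_2$ and $h'$ around $D_1$, and put
$$
\Delta=\gamma_h(\omega_1)\gamma_{h'}(\omega_2)-\gamma_h(\omega_2)\gamma_{h'}(\omega_1).
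$$
As the cut-offs shrink, $\Delta$ tends to $AA_1\neq0$, because $C_{D_1}(D_1,\omega_1)=0$. Fix them so that $\Delta\neq0$. Then $\gamma_h,\gamma_{h'}$ is $\sqrt{D_1}$ times an $E$-basis of $H^+$. By \eqref{eqn:ab}, the determinant formed with $\gamma'_h,\gamma'_{h'}$ is $-\Delta/(ab)$. Therefore
\begin{equation}\label{eqn:Delta}
p^+\approx\Delta,\qquad p^-\approx\Delta/(ab).
\end{equation}

Poincar\'e duality gives an $E$-valued pairing between $H^+$ and $H^-$. Computing it in the basis $\omega_j\pm\bar\omega_j$ of $M_B\otimes\C$, we find that
$$
\mathcal B(h,h')=\sum_{j=1}^2\frac{\gamma_h(\omega_j)\,\gamma'_{h'}(\omega_j)}{Q_j}
=\frac{\gamma_h(\omega_1)\gamma_{h'}(\omega_2)}{aQ_1}+\frac{\gamma_h(\omega_2)\gamma_{h'}(\omega_1)}{bQ_2}
$$
lies in $\sqrt{D_1D_2}\,E$. The same holds for $\mathcal B(h',h)$, and
$$
\mathcal B(h,h')-\mathcal B(h',h)=\frac{(1-\varkappa)\,\Delta}{aQ_1}.
$$
Since $1-\varkappa\in\Q_{>0}$, we get $\Delta\approx aQ_1\approx bQ_2$. Now use \eqref{eqn:ab} and \eqref{eqn:Delta}.
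\end{proof}

\subsection{Conclusion of proof}
Since $c\epsilon$ is real, $\bar c\sim c$. So Prop.\,\ref{prop:split} and Prop.\,\ref{prop:deRham} give
$$
\frac{Q_2}{A_j}=\frac{\bar c\,\langle\omega_W,\bar\omega_W\rangle}{C_{D_j}(D_j,\omega_W)}
\sim\frac{\langle\omega_2,\bar\omega_W\rangle}{\pi^{11/2-k}L_j}\approx\pi^{2k-5}\,\frac{L_1L_2}{L_j}.
$$
By \eqref{eqn:A} we have $A\approx\pi$. Prop.\,\ref{prop:alternating} now reads $p^+\approx\pi^{2k-4}L_1$ and $p^-\approx\pi^{2k-4}L_2$. In view of \eqref{eqn:periods},
\begin{equation}\label{eqn:almost}
L_1/c^+\in E\otimes\cK,\qquad L_2/c^-\in E\otimes\cK .
\end{equation}

It remains to descend from $\cK$ and to pass to other twists. We apply \cite[Thm.\,7.1.2]{grobner-raghuram} to $\Pi$. It provides non-zero numbers $\Omega^\pm({}^\iota\Pi)$ such that
\begin{equation}\label{eqn:GR}
(\iota,\xi)\ \longmapsto\ \frac{L(\frac12,{}^\iota\Pi\otimes\xi)}{\g(\xi)^2\,\Omega^{\xi(-1)}({}^\iota\Pi)}
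\quad\text{is ${\rm Aut}(\C)$-equivariant.}
\end{equation}
In particular, the quotient of two non-zero central values of quadratic twists of the same parity lies in $E^\times$.

By Prop.\,\ref{prop:nonvanishing} there is an admissible pair $(D_1,D_2)$, and a second one $(D_1',D_2')$ prime to the first. The corresponding fields satisfy $\cK\cap\cK'=\Q(i)$. Applying \eqref{eqn:almost} to both pairs, we see that $L_1/c^+$ and $L_2/c^-$ lie in $E\otimes\Q(i)$. All their components are real, and $E$ is totally real. So they lie in $E^\times$.

Consequently \eqref{eqn:GR} remains true with $c^\pm({}^\iota F)$ in place of $\Omega^\pm({}^\iota\Pi)$. This is (ii) and (iii) of Thm.\,\ref{thm:main}, and (i) is the case $\xi=1$. \hfill$\Box$

\subsection{A final comment}
Let $k$ be even, and let $\xi_+$ and $\xi_-$ be an even and an odd character. If $L(k-1,F,\xi_-)\neq0$, then Thm.\,\ref{thm:main} gives
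$$
\frac{L(k-1,F,\xi_+)}{L(k-1,F,\xi_-)}\ \in\ \frac{\g(\xi_+)^2}{\g(\xi_-)^2}\cdot\frac{c^+}{c^-}\cdot E\,\Q(\xi_+,\xi_-),
$$
with the reciprocity law. This is the counterpart, for these symplectic motives, of the theorem of Bhagwat and Raghuram for orthogonal groups.

We have not treated higher level, vector-valued weights, or non-quadratic twists in odd weight. At higher level one would have to find the contribution of the ramified primes to the sign of $\varkappa$. In odd weight the representations $\tP^\pm$ are not automorphic. The restriction to degree two is essential to the method, since a bilinear form can compute a determinant only on a space of dimension two.

\end{document}
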